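# The qDE/IM correspondence and completeness of the Bethe ansatz for untwisted quantum affine algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be any simple Lie algebra, let $q$ not be a root of unity, and let $Z$ be a nonresonant twist. We prove that the joint eigenvalues of the XXZ transfer matrices on finite-dimensional $U_q(\hat{\mathfrak g})$-modules are in bijection with $Z$-twisted Miura $q$-opers. Each oper has exactly one eigenline in the simple module prescribed by its singularities, and the generalized eigenspace is the regular representation of the local ring of the scheme of opers. We deduce that every admissible solution of the Bethe equations gives an eigenvector, and that the Bethe ansatz is complete for long generic chains.

## 1. Introduction

### 1.1. Previous results

Frenkel, Koroteev, Sage and Zeitlin [FKSZ] matched nondegenerate $q$-opers with nondegenerate solutions of Bethe equations. They proposed that $q$-opers describe the spectra of XXZ-type models, and called this the *qDE/IM correspondence*. The analogous statements for Gaudin models are theorems [FFR, Ry].

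For general $\mathfrak g$, previous results go from eigenvalues to equations. Frenkel and Hernandez [FH1] proved that for a formal twist every eigenvalue is expressed through Baxter polynomials. They conjectured a bijection with the solutions of the Bethe equations, which were derived in [FJMM, FH2]. Francone and Leclerc [FL] identified $q$-characters with canonical coordinates of opers in types ADE. Zeitlin [Z] did so in all types, using opers twisted by a diagram automorphism. We use these twisted opers.

The converse direction, with multiplicities, is known for products of vector representations of $\mathfrak{gl}_N$: see [MTV] for XXX, [RTV] for XXZ, and [CLV] for a super version. See also [TV] for $\mathfrak{sl}_2$. Ekhammar, Shu and Volin [ESV] conjectured such a description in simply laced types. To my knowledge, the converse and completeness have remained open in general type.

### 1.2. Transfer matrices

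Let $I$ be the Dynkin diagram of $\mathfrak g$ and $W$ its Weyl group. Put $C_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$ and $(\alpha_i,\alpha_i)=2d_i$, with $d_i=1$ for short roots, and put $q_i=q^{d_i}$. Let $H$ be the torus whose characters are the weights of $\mathfrak g$. Fix $\log q$ and define $q^\mu\in H$ by $(q^\mu)^\nu=q^{(\mu,\nu)}$. Throughout, $Z\in H$ is **nonresonant**:
$$Z^\alpha\notin q^{(\alpha,\alpha)\mathbb Z}\quad\text{for every root }\alpha .$$

A *tuple* is a family $Q=(Q_i)_{i\in I}$ of power series in $z$ with constant term $1$. In a formula attached to the node $i$ we write $f^\pm(z)=f(q_i^{\pm1}z)$. Set
$$\Pi_i[Q](z)=\prod_{j\ne i}\prod_{s=1}^{-C_{ij}}Q_j(q^{1-C_{ij}-2s}z),\qquad \Theta_i[Q]=\frac{Q_i^+Q_i^-}{\Pi_i[Q]} .$$
The quantum Cartan matrix is invertible at each $q^m$, $m\geq1$. Taking logarithms shows that for each tuple $\Lambda$ there is a unique tuple $F^\Lambda$ with $\Theta[F^\Lambda]=1/\Lambda$.

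Consider *sites* $k=1,\dots,N$ with colours $i_k\in I$ and parameters $b_k\in\mathbb C^\times$. Put
$$\Lambda_i(z)=\prod_{k:\,i_k=i}(1-b_kz),\qquad \lambda=\sum_i(\deg\Lambda_i)\,\omega_i .$$
Let $M(\Lambda)=M(b)$ be the tensor product, in any order, of the fundamental modules $L(Y_{i_k,1/b_k})$. Let $L(\Lambda)$ be the simple module with the same highest monomial. Every simple finite-dimensional module of type 1 is some $L(\Lambda)$. For a polynomial tuple $Q$ put $\operatorname{wt}(Q,\Lambda)=\lambda-\sum_i(\deg Q_i)\alpha_i$.

We use the conventions of [FH1]. The transfer matrices $t_V(z,u)=\operatorname{Tr}_{V(z)}((u\otimes1)\mathcal R)$ commute and preserve weights, and $V\mapsto t_V$ is a ring homomorphism. On a weight space of weight $\mu$ we always take $u=Zq^\mu$, so that $t_V(0)$ is the scalar $\operatorname{ch}V(Z)$. The coefficients of the $t_V$, for finite-dimensional $V$, generate the **Bethe algebra**. An *eigenvalue* means a joint eigenvalue of this algebra.

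Define $\chi_{Q,\Lambda}(V)$ by substituting in the $q$-character of $V$
$$Y_{i,a}\mapsto Z^{\omega_i}\frac{P_i(az/q_i)}{P_i(azq_i)},\qquad P=F^\Lambda Q.\tag{1}$$

### 1.3. Opers

If $\mathfrak g$ is simply laced, let $G$ be its simply connected group and let $\sigma=1$. For $\mathfrak g$ of type $B_n,C_n,F_4,G_2$, let $G$ be simply connected of type $A_{2n-1},D_{n+1},E_6,D_4$, with its pinned automorphism $\sigma$ of order $2,2,2,3$.

Let $J$ be the Dynkin diagram of $G$. Then $I=J/\sigma$, and the orbit $i$ has $d_i$ elements. We lift $I$ to a connected subdiagram of $J$. Summing over orbits identifies the weights of $\mathfrak g$ with the $\sigma$-invariant weights of $G$, and the roots of $\mathfrak g$ with orbit sums of roots. It identifies $W$ with the $\sigma$-fixed part of the Weyl group of $G$. We lift $Z$ to $\prod_{i\in I}\alpha_i^\vee(Z^{\omega_i})\in G$.

Order $I=\{1,\dots,r\}$ and choose integers $\xi_i$ with $\xi_j-\xi_i=\min(d_i,d_j)$ for adjacent $i<j$. Put $z_i=q^{\xi_i}z$ and $p=q^{-2}$. With $\varphi_k:SL_2\to G$ the root homomorphisms, define
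$$\mathcal A(z)=a_1(z)\cdots a_r(z),\qquad a_i=\varphi_i\begin{pmatrix}g_i&\Lambda_i(z_i)\\0&g_i^{-1}\end{pmatrix},\qquad g_i=Z^{\omega_i}\frac{Q_i(z_i/q_i)}{Q_i(z_iq_i)} .$$
For $\sigma=1$ this is the Miura oper of [FKSZ] with step $p$, up to shifts of the arguments. We show in §2.2 that there is a unique $\Psi\in B_+(\mathbb C[[z]])$ with
$$\Psi(pz)\,Z=\mathcal A(z)\,\sigma(\Psi(z)),\qquad \Psi(0)\in N_+ .\tag{2}$$
The oper is *$Z$-twisted* if $\Psi$ is rational. Its *Plücker vectors* are $\psi_k=e_k^*\Psi$ for $k\in J$, where $e_k^*$ is the highest weight coordinate on the $k$th fundamental representation of $G$.

**Definition.** For a polynomial tuple $\Lambda$, let $\overline{\mathrm{Op}}(\Lambda)_\mu$ be the set of polynomial tuples $Q$ with $\operatorname{wt}(Q,\Lambda)=\mu$ for which all $\psi_k$ are polynomial. Let $\mathrm{Op}(\Lambda)_\mu$ be the subset where no $\psi_k$ vanishes anywhere on $\mathbb C$. Its scheme structure is given by the vanishing of the coefficients of $z^m$, $m>e$, in all $\psi_k$. By Proposition 11 this is independent of $e\gg0$.

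Write $\Lambda'\le\Lambda$ if $\Lambda=\Lambda'\Theta[D]$ with $\Lambda'$ and $D$ polynomial tuples. We show in §2.2 that $\bigsqcup_\Lambda\mathrm{Op}(\Lambda)$ is the set of torus gauge classes of $Z$-twisted opers of the above form, and that
$$\overline{\mathrm{Op}}(\Lambda)_\mu\cong\bigsqcup_{\Lambda'\le\Lambda}\mathrm{Op}(\Lambda')_\mu\quad\text{as sets.}\tag{3}$$
Thus $\mathrm{Op}(\Lambda)$ consists of the opers whose singularities are exactly $\Lambda$.

### 1.4. Results

**Theorem A.** *Let $\Lambda$ be any polynomial tuple and $\mu$ any weight.*

1. *Every eigenvalue on $M(\Lambda)_\mu$ equals $\chi_{Q,\Lambda}$ for a unique $Q\in\overline{\mathrm{Op}}(\Lambda)_\mu$.*
2. *Let $Q\in\mathrm{Op}(\Lambda)_\mu$. Then $\chi_{Q,\Lambda}$ is an eigenvalue on $L(\Lambda)_\mu$, and on no other composition factor of $M(\Lambda)$. The local ring of $\mathrm{Op}(\Lambda)_\mu$ at $Q$ is a finite-dimensional complete intersection. It is the image of the Bethe algebra on the generalized eigenspace, and that space is its regular representation. The eigenvector is unique up to a scalar.*
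3. *If $\mathfrak g$ is simply laced, every $Q\in\overline{\mathrm{Op}}(\Lambda)_\mu$ gives an eigenvalue on $M(\Lambda)_\mu$.*

Call $\Lambda$ *minimal* if it is minimal for $\le$. By Lemma 2 this holds whenever no two roots of $\prod_i\Lambda_i$ have ratio in $q^{\mathbb Z\setminus\{0\}}$. In particular it holds for generic chains and for homogeneous chains.

**Corollary B (qDE/IM correspondence).**

1. *The map $(Q,\Lambda)\mapsto\chi_{Q,\Lambda}$ is a bijection from $\bigsqcup_\Lambda\mathrm{Op}(\Lambda)$ onto the set of all eigenvalues on finite-dimensional modules of type 1.*
2. *If $\Lambda$ is minimal, the Bethe algebra of $M(\Lambda)_\mu$ is $\mathbb C[\mathrm{Op}(\Lambda)_\mu]$, and $M(\Lambda)_\mu$ is its regular representation. So the Bethe algebra is maximal commutative, and there are $\dim M(\Lambda)_\mu$ opers counted with multiplicity.*

The Bethe equations, one for each root $x$ of each $Q_i$, are
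$$Z^{\alpha_i}\frac{Q_i(x/q_i^2)}{Q_i(xq_i^2)}=-\frac{(\Lambda_i\Pi_i[Q])(x/q_i)}{(\Lambda_i\Pi_i[Q])(xq_i)} .$$
A solution is *admissible* if each $Q_i$ has simple roots and none of these numerators and denominators vanishes.

**Theorem C (Bethe ansatz).**

1. *For every $\Lambda$, every admissible solution lies in $\mathrm{Op}(\Lambda)$. It therefore determines a unique eigenline in $L(\Lambda)$.*
2. *Let $\mu=\lambda-\sum v_i\alpha_i$ with $\deg\Lambda_i\ge2v_i\geq 0$ for all $i$. For $b$ in a dense Zariski open set, the spectrum on $M(b)_\mu$ is simple, and the admissible solutions with $\deg Q_i=v_i$ give an eigenbasis.*

We do not treat resonant twists. For non-minimal $\Lambda$, we do not decide which opers with $\Lambda'<\Lambda$ also occur on $L(\Lambda)$.

The proof constructs no Bethe vectors and counts no solutions. We add many sites and let all sites vary. The total spectrum then becomes one irreducible variety (§4). A local deformation shows that every oper is a smooth point of this variety (§5). Sending the added sites to infinity returns us to the original chain (§6).

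## 2. Formal theory

### 2.1. Bäcklund transformations

Put
$$\mathrm{Wr}_i(f,g)=\frac{f^-g^+-Z^{-\alpha_i}f^+g^-}{1-Z^{-\alpha_i}} .$$
By nonresonance, $\mathrm{Wr}_i(z^a,z^b)$ is a nonzero multiple of $z^{a+b}$. So for any tuples $Q,\Lambda$ there is a unique series $\tilde Q_i$ satisfying the $QQ$-relation
$$\mathrm{Wr}_i(Q_i,\tilde Q_i)=\Lambda_i\,\Pi_i[Q].\tag{4}$$
It has constant term $1$, and its coefficients are polynomials in those of $Q$ and $\Lambda$.

The transformation $s_i$ replaces $Q_i$ by $\tilde Q_i$ and $Z$ by $s_iZ$. Adapting the terminology of [MV], call a polynomial pair $(Q,\Lambda)$ **fertile** if all its iterated transforms are polynomial. Comparing degrees in (4) gives
$$\operatorname{wt}(s_iQ,\Lambda)=s_i\operatorname{wt}(Q,\Lambda).\tag{5}$$
The degree of each transform is bounded in terms of the degrees of $Q$ and $\Lambda$. Hence fertility is a Zariski closed condition on pairs of bounded degree.

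If $(Q,1)$ is fertile, then $Q=1$. Indeed, by (5) the whole $W$-orbit of $\sum(\deg Q_i)\alpha_i$ lies in the positive cone, and an orbit sums to zero.

Part (a) of the next lemma is a form of the Weyl symmetry of [FH3]. Put $V_j=L(Y_{j,1})$.

**Lemma 1.** *(a) $\chi_{Q,\Lambda}$ is unchanged by $s_i$.*

*(b) For any commutative coefficient algebra, $P\mapsto(\chi_{P,1}(V_j))_j$ is a bijection from tuples onto families of series with constant terms $\operatorname{ch}V_j(Z)$. Its inverse is given by universal polynomials whose coefficients are rational in $Z$ and regular at nonresonant $Z$.*

*Proof.* (a) Multiplying $Q$ by $F^\Lambda$ reduces us to $\Lambda=1$ and $Q=P$. Every $q$-character is a polynomial in the $Y_{j,a}^{\pm1}$ with $j\ne i$ and the $Y_{i,a}(1+A_{i,aq_i}^{-1})$ [FM, Theorem 5.1]. With $x=azq_i$ and $\Pi=\Pi_i[P]$, the last expression becomes
$$\frac{Z^{\omega_i}}{P_i(x)}\Big(P_i(x/q_i^2)+Z^{-\alpha_i}P_i(xq_i^2)\frac{\Pi(x/q_i)}{\Pi(xq_i)}\Big).$$
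It differs from its transform by a multiple of $\Pi(xq_i)R(x/q_i)-\Pi(x/q_i)R(xq_i)$, where $R=\mathrm{Wr}_i(P_i,\tilde P_i)$. This vanishes by (4).

(b) Write $P_i=1+\sum c_{i,m}z^m$. The coefficient of $z^m$ in $\chi_{P,1}(V_j)$ is $\sum_iE_{ji}(Z)c_{i,m}$ plus a polynomial in the earlier coefficients. It suffices to show that $\det E$ is a nonzero constant multiple of
$$\delta(Z)=Z^\rho\prod_{\alpha>0}(1-q^{m(\alpha,\alpha)}Z^{-\alpha}).$$
The highest monomials give $\det E=cZ^\rho+(\text{lower weights})$ with $c\ne0$. Linearizing (4) and (a) at $P=1$ gives
$$\frac{\det E(Z)}{\det E(s_iZ)}=\frac{\partial\tilde c_{i,m}}{\partial c_{i,m}}=\frac{1-q_i^{2m}Z^{-\alpha_i}}{Z^{-\alpha_i}-q_i^{2m}}=\frac{\delta(Z)}{\delta(s_iZ)} .$$
So $\det E/\delta$ is $W$-invariant. The Laurent polynomials $\delta(Z)$ and $\delta(w_0Z)$ have no common factor, so this quotient has no poles. It is a $W$-invariant Laurent polynomial of the form $c+(\text{lower weights})$, and hence equals $c$. ∎

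**Lemma 2.** *If $D\ne1$ is a polynomial tuple, the zeros of the rational functions $\Theta_j[D]$, $j\in I$, include two distinct points with ratio in $q^{\mathbb Z}$.*

*Proof.* Fix a $q^{\mathbb Z}$-orbit containing a root of $D$, and order it by the exponent of $q$. Among its points $q_jx$, with $j\in I$ and $D_j(x)=0$, take the largest. It is a zero of $D_j^-$. The zeros of $\Pi_j[D]$ on the orbit have the form $q^sx'$ with $D_k(x')=0$ and $|s|<d_k$, so they are smaller. Thus the chosen point is a zero of $\Theta_j[D]$. The same argument applies to the smallest point $x/q_j$. ∎

### 2.2. The chain attached to an oper

Let $\Delta_k(g)=e_k^*ge_k$ be the principal minors. The torus part of (2) has the unique solution
$$\Delta_{\sigma^m(i)}(\Psi(pz))=Q_i(q^{2m}z_i/q_i),\qquad 0\le m<d_i .\tag{6}$$
The unipotent part is found by induction on height. At each stage we must invert $p^m-\operatorname{Ad}(Z)\sigma$ on the span of a $\sigma$-orbit of root vectors. If the orbit has size $s$ and sum $\alpha$, then $(\alpha,\alpha)=2s$ and $(\operatorname{Ad}(Z)\sigma)^s=Z^\alpha$ there. So nonresonance gives existence and uniqueness of $\Psi$, over any coefficient algebra.

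Apply $a_r,\dots,a_1$ in turn to $\sigma(\Psi(z))$. Just before $a_i$ is applied, the minors on the orbit of $j\neq i$ are constant multiples of $Q_j(q^{2m}z_j/q_j)$. Here $0\le m<d_j$ if $j>i$, and $0<m\le d_j$ if $j<i$. By the choice of $\xi$, those at the nodes adjacent to $i$ are exactly the factors of $\Pi_i[Q](z_i)$.

Now insert between the $a_i$ the torus elements given by the same formulas with a tuple $D$ in place of $Q$. This shows that the *gauge transformation*
$$(Q,\Lambda)\mapsto(QD,\ \Lambda\,\Theta[D])$$
multiplies $\psi_{\sigma^m(i)}(pz)$ by $D_i(q^{2m}z_i/q_i)$. It preserves $F^\Lambda Q$, and for rational $D$ it preserves $\operatorname{wt}$. By Lemma 1(b), two pairs have the same $\chi$ if and only if they are gauge equivalent.

Let $\mathcal F=N_-\backslash G$. The vectors $e_k^*g$ embed it as a closed subvariety of a product of punctured vector spaces. Call $(x,x')\in\mathcal F^2$ a *$k$-step* if $x=N_-g$ and $x'=N_-\varphi_k(h)g$ with $h\in SL_2$. For fixed $x$, the possible $x'$ form a copy of $\mathbb C^2\setminus0$, parametrized by the first row of $h$. Only the $k$th Plücker vector changes, and $\ell=h_{12}$ is a well-defined regular function of the step. Put $\tilde\Delta_k(g)=\Delta_k(g\dot s_k)$. The minor identity [FZ, Theorem 1.17] gives
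$$\Delta_k(x)\tilde\Delta_k(x')-\tilde\Delta_k(x)\Delta_k(x')=\ell\prod_{l\sim k}\Delta_l(x).\tag{7}$$
Right translation by $G$ preserves steps and $\ell$. Closely related constructions appear in [KZ, FL, KLLPW].

Start from $\Psi_0=\Psi(z)$. For $m\in\mathbb Z$, pass from $\Psi_m$ to $\Psi_{m+1}$ by multiplying on the left by $\sigma^{-m-1}(a_i(p^mz))$ for $i=r,\dots,1$ in turn. By (2), $\Psi_m$ is $\sigma^{-m}(\Psi(p^mz))$ times a constant torus element. In $\mathcal F$ we obtain a bi-infinite **chain** of steps labelled $(m,i)$. Its Plücker vectors are constant linear transforms of shifts of the $\psi_k$.

Put $x=p^mz_i$. At step $(m,i)$ we have $\ell=\Lambda_i(x)$. Up to nonzero constants independent of $Q$ and $\Lambda$, we also have
$$\Delta_k:\ Q_i(xq_i)\rightsquigarrow Q_i(x/q_i),\qquad \tilde\Delta_k:\ \tilde Q_i(xq_i)\rightsquigarrow\tilde Q_i(x/q_i),\qquad \prod_{l\sim k}\Delta_l=\Pi_i[Q](x),\tag{8}$$
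and (7) becomes (4). The assertion about $\tilde\Delta_k$ is the first case of the next lemma.

**Lemma 3.** *Let $\tau=s_{i_1}\cdots s_{i_l}\in W$, with a $\sigma$-fixed lift $\dot\tau$. Up to nonzero constants, the principal minors of $\Psi\dot\tau$ are given by (6) for the tuple $s_{i_l}\cdots s_{i_1}Q$. If $(Q,\Lambda)$ is fertile, then $\Psi$ is rational.*

*Proof.* Suppose the first claim holds for $\tau$, with tuple $Q'$. The series $\Psi\dot\tau$ solves the difference equation in (2) with twist $Z'=\tau^{-1}Z$. Write $\tilde\Delta_i(\Psi(pz)\dot\tau)=R(z_i/q_i)$.

Follow that equation once around the $\sigma$-orbit of $i$. Applying $a_i$ rescales the arguments of $\Delta_i$ and $\tilde\Delta_i$ by $p^{d_i}$, and multiplies them by $Z'^{\omega_i}$ and $Z'^{\omega_i-\alpha_i}$ respectively. So (7) says that $\mathrm{Wr}_i(Q_i',R)$, formed with $Z'$, is a nonzero constant multiple of $\Lambda_i\Pi_i[Q']$. Hence $R$ is a nonzero multiple of $\tilde Q_i'$. This proves the claim for $\tau s_i$.

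Unfold a reduced word for $w_0\in W$ to one for $G$. The principal minors of $g$ times the prefixes of this word map their nonvanishing locus in $B_+$ isomorphically onto a torus [BFZ, Lemma 2.12]. Nodes in one $\sigma$-orbit are not adjacent, so for $g=\Psi$ these minors are among those just computed. If $(Q,\Lambda)$ is fertile they are nonzero polynomials, so $\Psi$ is rational. ∎

Suppose $\Psi$ is rational. A unique rational gauge transformation makes all $\psi_k$ polynomial and nowhere zero. The chain then consists of regular maps $\mathbb C\to\mathcal F$. So the new $Q_i$ and $\Lambda_i$, being values of $\Delta$ and $\ell$, are polynomials. This proves the description of gauge classes in §1.3, and (3).

## 3. Eigenvalues are fertile

We identify $v=(v_i)$ with $\sum v_i\alpha_i$ and use the following theorem.

**Theorem** ([FH1, Theorems 4.8, 5.9, 5.11]). *For a formal twist, there are commuting operator-valued polynomials $\mathsf Q_i(z)$ on $M(b)_{\lambda-v}$, with $\mathsf Q_i(0)=1$ and $\deg\mathsf Q_i\le v_i$, such that $t_V=\chi_{\mathsf Q,\Lambda}(V)$ for all $V$.*

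Here $F_i^\Lambda\mathsf Q_i$ is a prefundamental transfer matrix divided by its constant term.

Lemma 1(b) expresses $\mathsf Q$ through the $t_{V_j}$. The $R$-matrix on site $k$ is a power series in $zb_k$. So the entries of $\mathsf Q$ are polynomial in $b$, rational in $Z$, and regular at nonresonant $Z$. The theorem therefore holds for every nonresonant $Z$ and every $b\in\mathbb C^N$, with zero entries allowed.

The coefficients of $\mathsf Q$ generate the Bethe algebra. From now on we identify an eigenvalue on $M(b)$ with the corresponding eigenvalue $Q$ of $\mathsf Q$. Eigenvalues and multiplicities depend only on composition factors, so they do not depend on the order of the sites.

**Lemma 4.** *Let $M$ be a finite-dimensional module. The eigenvalues of the $t_V$ on $M_\mu$ with twist $Z$ are the same as those on $M_{s_i\mu}$ with twist $s_iZ$.*

*Proof.* Eigenvalues are ring homomorphisms from the Grothendieck ring to $\mathbb C((z))$, and distinct ones are linearly independent. So it suffices to compare the traces of all $t_V$. Let $X$ be a coefficient of the $R$-matrix on $V(z)\otimes M$. We must show that its diagonal blocks on $V_\nu\otimes M_\mu$ and $V_{s_i\nu}\otimes M_{s_i\mu}$ have equal traces.

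Decompose $V$ and $M$ into simple $U_{q_i}(\mathfrak{sl}_2)$-modules spanned by weight vectors. The diagonal block $X'$ of $X$ on a summand $V'\otimes M'$ intertwines the coproduct $\Delta$ with $\Delta^{op}$. This summand is multiplicity free. So $X'=R\,\Delta(c)$, where $R$ is the $R$-matrix of $U_{q_i}(\mathfrak{sl}_2)$ and $c$ is a polynomial in the Casimir element.

The antipode satisfies $(S\otimes S)R=R$ and $S(c)=c$. Hence
$$(S\otimes S)(R\,\Delta(c))=\Delta^{op}(c)R=R\,\Delta(c).$$
So $X'$ is self-adjoint for the product of the invariant bilinear forms on $V'$ and $M'$. These forms pair the line of weight $\nu$ with the line of weight $s_i\nu$. The corresponding diagonal entries of $X'$ are therefore equal. ∎

**Proposition 5.** *If all $b_k\ne0$, every eigenvalue $Q$ on $M(b)_\mu$ is fertile, and $\operatorname{wt}(Q,\Lambda)=\mu$.*

*Proof.* By Lemmas 1 and 4, $s_iQ$ is an eigenvalue on $M(b)_{s_i\mu}$ with twist $s_iZ$. So it is polynomial, and we can iterate. By (5) and the degree bound, the whole $W$-orbit of $\operatorname{wt}(Q,\Lambda)-\mu$ lies in the positive cone. So this weight is zero. ∎

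Setting $b_k=0$ sends site $k$ to infinity.

**Lemma 6.** *Let all entries of $b$ be nonzero, and add sites $b'=0$ of total weight $\lambda'$. As a module for $\mathsf Q$, the space $(M(b)\otimes M(b'))_{\lambda+\lambda'-v}$ has a filtration with quotients*
$$M(b)_{\lambda-v'}\otimes M(b')_{\lambda'-(v-v')},$$
*on which $\mathsf Q$ acts through the first factor. Let $\pi$ take the coefficient of the highest vector of $M(b')$. Then $\pi$ commutes with $\mathsf Q$ and is an isomorphism on each generalized eigenspace with $\deg Q=v$.*

*Proof.* At $b'=0$ the $R$-matrix on $V\otimes M(b')$ is that of $U_q(\mathfrak g)$. It acts on $V_\nu\otimes M(b')_{\mu'}$ by $q^{-(\nu,\mu')}$, plus terms lowering $\mu'$. On the quotients this replaces $u=Zq^{\mu+\mu'}$ by $Zq^\mu$, as required. By Proposition 5, the eigenvalues on the quotient indexed by $v'$ have degree exactly $v'$. ∎

## 4. The spectrum of a long chain is irreducible

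Put $n=\sum v_i$. Call $Q$ *separated* if no two of its $n$ roots, counted with multiplicity and over all colours, have ratio in $q^{\mathbb Z}$.

We need one observation about (4). Let $\mathcal K_i[Q]$ be the space of polynomials $f$ with $f\,\Pi_i[Q]\in\mathrm{Wr}_i(Q_i,\mathbb C[z])$. We have
$$\mathrm{Wr}_i(Q_i,Q_i\phi)=Q_i^+Q_i^-\,\frac{\phi^+-Z^{-\alpha_i}\phi^-}{1-Z^{-\alpha_i}} ,\tag{9}$$
and $\phi\mapsto\phi^+-Z^{-\alpha_i}\phi^-$ is bijective on $\mathbb C[z]$. Therefore
$$f\in\mathcal K_i[Q]\iff f\,\Pi_i[Q]\bmod Q_i^+Q_i^-\ \text{ lies in the $v_i$-dimensional space }\mathrm{Wr}_i(Q_i,\mathbb C[z]_{<v_i}).\tag{10}$$

**Lemma 7.** *Let $K\supset\mathbb C$ be an algebraically closed field with a valuation $|\cdot|$ trivial on $\mathbb C$. For $f=\prod(1-z/x)$ put $f^\flat=\prod_{|x|=1}(1-z/\bar x)$, a polynomial over the residue field. If $(Q,\Lambda)$ is fertile over $K$, then $(Q^\flat,\Lambda^\flat)$ is fertile for some nonresonant twist. Moreover, every root of $Q$ has the same absolute value as some root of $\Lambda$.*

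*Proof.* Scale $f$ to have Gauss norm $1$. Its reduction is a constant times $z^{m(f)}f^\flat$, where $m(f)$ counts the roots with $|x|<1$. The Wronskian of two nonzero reductions is nonzero. So (4) survives reduction up to a nonzero constant.

Put $\nu=\sum m(\Lambda_j)\omega_j-\sum m(Q_j)\alpha_j$. Comparing orders at $z=0$ gives $m(\tilde Q_i)-m(Q_i)=\langle\alpha_i^\vee,\nu\rangle$. Cancelling the powers of $z$ gives (4) for $Q^\flat,\tilde Q_i^\flat,\Lambda^\flat$, with the nonresonant twist $Zq^{2\nu}$. The transformation $s_i$ changes $\nu$ to $s_i\nu$, so the argument iterates.

For the last claim, rescale $z$ so that a given root of $Q$ has absolute value $1$. Then $Q^\flat\ne1$, which forces $\Lambda^\flat\ne1$. ∎

**Proposition 8.** *Let $K\supset\mathbb C$ be algebraically closed. Suppose $\Lambda$ has $w_i\ge3^n$ sites of each colour $i$, with $b_k\in K^\times$ and with the ratios $b_k/b_1$, $k\geq 2$, algebraically independent over $\mathbb C$. Then every fertile $Q$ over $K$ with $n$ roots is separated.*

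*Proof.* We use induction on $n$, for all nonresonant twists at once. The case $n\le1$ is trivial. Let $n\ge2$ and suppose that $Q$ is not separated.

*Step 1: the ratios of the roots are constants.* Let $B$ be a set of sites such that $B$ and its complement both contain at least $3^{n-1}$ sites of each colour. Let $K_B\subset K$ be the algebraic closure of the field generated over $\mathbb C$ by the ratios $b_k/b_l$ with $k,l$ both in $B$ or both outside $B$.

Suppose a ratio $x/x'$ of roots of $Q$ is not in $K_B$. Then there is a valuation of $K$, trivial on $K_B$, with $|x|\ne|x'|$. By Lemma 7 the roots of $Q$ fall into two nonempty groups, with the absolute values of the roots of $\Lambda$ in $B$ and outside $B$. Rescale and reduce each group. The field $K_B$ embeds in the residue field, so the induction hypothesis applies and each group is separated. Roots in different groups have different absolute values. So $Q$ is separated, a contradiction.

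Thus $x/x'$ lies in every $K_B$ and is killed by every derivation $\sum_{k\in B}b_k\partial/\partial b_k$. For each $k$ we can use both a set $B\not\ni k$ and $B\cup\{k\}$. Hence $x/x'$ is killed by each $b_k\partial/\partial b_k$, so it lies in $\mathbb C$.

*Step 2: $Q$ imposes exactly one condition on $\Lambda$.* Rescale $z$ so that $Q$ has complex coefficients. The ratios of the $b_k$ are unchanged. Let $\mathbb A_i$ be the affine space of complex polynomials of degree $\le w_i$ with constant term $1$. The closed set
$$\mathcal L=\{\Lambda'\in\textstyle\prod_i\mathbb A_i:(Q,\Lambda')\text{ is fertile}\}$$
has a $K$-point of transcendence degree at least $\sum w_i-1$. So it has codimension at most one. It is contained in $\prod_i(\mathcal K_i[Q]\cap\mathbb A_i)$. Since $w_i\ge2v_i$, this product has codimension $\sum_i\operatorname{codim}\mathcal K_i[Q]$.

We claim that
$$\mathcal K_j[Q]=\mathbb C[z]\ \Longrightarrow\ \Theta_j[Q]\text{ has no zeros.}\tag{11}$$
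Otherwise some $f/\Theta_j[Q]$, with $f$ a polynomial, has exactly one pole in $\mathbb C^\times$. By (9) it has the form $\phi^+-Z^{-\alpha_j}\phi^-$ with $\phi$ rational. But such a function has either no poles or at least two distinct poles in $\mathbb C^\times$.

By (11) and Lemma 2, not all $\mathcal K_j[Q]$ equal $\mathbb C[z]$. So one space $\mathcal K_i[Q]$ has codimension one, the others equal $\mathbb C[z]$, and $\mathcal L$ is the whole product.

*Step 3: this forces $n=1$.* Let $\Lambda_i$ now range over $\mathcal K_i[Q]\cap\mathbb A_i$. Let $D_i$ be the greatest common divisor of the resulting $\tilde Q_i$, with $D_i(0)=1$. Put $D_j=Q_j$ for $j\ne i$, and $\Pi=\Pi_i[Q]=\Pi_i[D]$.

First, $D_i$ divides $Q_i$. Fix $z_0\ne0$. Interpolate modulo $(z-z_0)\Pi^+\Pi^-$ the constant germs equal to $Z^{-m\alpha_i}$ at $q_i^{2m}z_0$ and to $0$ off this orbit. We get a polynomial $\phi$ of degree at most $2\deg\Pi$ such that $\phi(z_0)=1$ and $\Pi$ divides $\phi^+-Z^{-\alpha_i}\phi^-$. By (9), $\mathrm{Wr}_i(Q_i,Q_i\phi)/\Pi$ is a polynomial of degree at most $2v_i+\deg\Pi\le3n\le w_i$. It therefore lies in the linear span of our $\Lambda_i$, so $D_i$ divides $Q_i\phi$. As $z_0$ was arbitrary, $D_i$ divides $Q_i$.

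It follows from (4) that $D_i^+D_i^-$ divides $\Lambda_i\Pi$ for all our $\Lambda_i$. These span a hyperplane in $\mathbb C[z]_{\le w_i}$. So $\Theta_i[D]$ has at most one zero.

Let $j\ne i$. The tuple $s_iQ$ does not depend on $\Lambda_j$, and it is fertile for every $\Lambda_j\in\mathbb A_j$. By (10) and (11), applied with twist $s_iZ$, the function $\Theta_j[s_iQ]$ has no zeros. It equals $\Theta_j[D]$ divided by shifts of $\tilde Q_i/D_i$. For generic $\Lambda_i$ these shifts do not vanish at a prescribed point. So $\Theta_j[D]$ has no zeros.

Lemma 2 now gives $D=1$. Thus $Q_j=1$ for $j\ne i$, and $\Pi=1$. By (10), $n=v_i=\operatorname{codim}\mathcal K_i[Q]=1$. This contradicts $n\ge2$. ∎

Fix $v$, and fix $w$ with $w_i\ge2v_i$ for all $i$. Let $\mathcal P_w$ be the smooth variety of pairs of tuples with $\deg Q_i=v_i$ and $\deg\Lambda_i\le w_i$. Call $Q$ *coprime* if $\Pi_i[Q]$ is coprime to $Q_i^+Q_i^-$ for every $i$. Define three subsets of $\mathcal P_w$:

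- $\mathcal N_w$, where $Q$ is coprime and all $\tilde Q_i$ are polynomials;
- $\mathcal Y_w$, the closure of $\mathcal N_w$, with its reduced structure;
- $\mathcal S_w$, where $Q$ is an eigenvalue on $M(\Lambda)$.

By (10), $\mathcal N_w$ is a bundle of affine spaces over the open set of coprime $Q$, with fibres of dimension $\sum w_i-n$. So $\mathcal Y_w$ is irreducible of dimension $N=\sum w_i$.

**Proposition 9.** *We have $\mathcal S_w=\mathcal Y_w$. For a chain with $w_i$ sites of colour $i$ and generic $b$, the spectrum on $M(b)_{\lambda-v}$ is simple.*

*Proof.* Let $w'\ge w$. Dividing $\Lambda_i$ by $z^{w_i-2v_i+1}Q_i^+Q_i^-$ with remainder identifies $\mathcal P_{w'}$ with the product of $\mathcal P_w$ and an affine space. By (10), it identifies $\mathcal N_{w'}$ with the product of $\mathcal N_w$ and the same space. So $\mathcal Y_w=\mathcal Y_{w'}\cap\mathcal P_w$. Also $\mathcal S_w=\mathcal S_{w'}\cap\mathcal P_w$. For the first claim we may therefore assume $w_i\ge3^n$.

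The algebra generated by $\mathbb C[b]$ and the coefficients of $\mathsf Q$ is finite and torsion free over $\mathbb C[b]$. So every component of its spectrum dominates $\mathbb C^N$. By Lemma 6, $\mathcal S_w$ is the part with $\deg Q=v$ of the image of this spectrum under the finite map $(Q,b)\mapsto(Q,\Lambda)$. Hence $\mathcal S_w$ is closed. It has dimension $N$ because $M(b)_{\lambda-v}\ne0$.

By Propositions 5 and 8, the generic points of $\mathcal S_w$ are fertile and separated, so they lie in $\mathcal N_w$. Thus $\mathcal S_w\subset\mathcal Y_w$. Irreducibility and dimension give equality.

Return to any $w\ge2v$. The characteristic polynomials of linear combinations of the coefficients of $\mathsf Q$ are symmetric in sites of equal colour. So they are defined over the field generated by the coefficients of $\Lambda$. Since $\mathcal S_w$ is irreducible, the generic eigenvalues are conjugate over this field. They therefore have equal multiplicities, and it remains to find one simple eigenvalue.

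One exists for generic $b$ whenever $w\ge v$, by induction on $n$. The case $n=0$ is clear. Otherwise choose $i$ with $v_i>0$ and send one site of colour $i$ to infinity. Its weight space of weight $\omega_i-\alpha_i$ is a line. By Lemma 6, a simple eigenvalue of degree $v-\alpha_i$ for the remaining sites gives a simple eigenvalue of the whole chain. A simple eigenvalue persists under perturbation of $b$. ∎

## 5. Opers are smooth points of the spectrum

Let $\mathcal X^e_w\subset\mathcal P_w$ be the closed subscheme where all $\psi_k$ are polynomials of degree at most $e$.

**Proposition 10.** *For $e$ large, $\mathcal Y_w\subset\mathcal X_w^e$.*

*Proof.* An irreducible complex variety is not a countable union of proper closed subsets. So it suffices to show that the $\psi_k$ are polynomial at a very general point of $\mathcal Y_w$. At such a point $Q$ is separated, and by (10) we have $\Lambda_i(xq_i)\ne0$ for each root $x$ of $Q_i$. The point is fertile by Propositions 9 and 5, so $\Psi$ is rational by Lemma 3.

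Fix $a\in\mathbb C^\times$. We show that every member of the chain is regular at $z=a$. This holds far out in both directions, because $\Psi$ has finitely many poles. Since $Q$ is separated, at most one step creates a principal minor vanishing at $a$. The step matrices are regular at $a$, except at the step creating that minor and the step replacing it. If there is no such minor we are done. Otherwise, moving backwards shows that all members after the replacing step are regular.

For the earlier members, move forwards. Suppose $x=N_-g$ with $g$ regular at $a$, and let $x'=N_-\varphi_k(h)g$ be a step before the replacing one. Then
$$\Delta_k(x')=h_{11}\Delta_k(x)+\ell\cdot(\text{a function regular at }a),$$
and $\Delta_k(x)$ is nonzero at $a$. So $h_{11}$ is regular at $a$. By (8), at least one of $\Delta_k(x')$ and $\ell$ is nonzero at $a$. So the row $(h_{11},\ell)$ is nonzero at $a$, and $x'$ is regular there. ∎

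**Proposition 11.** *Let $e$ be as in Proposition 10. Let $y_0=(Q^0,\Lambda^0)\in\mathcal X^e_w$ have nowhere vanishing Plücker vectors. Then $y_0\in\mathcal Y_w$. Near $y_0$, the schemes $\mathcal X^e_w$ and $\mathcal Y_w$ coincide and are smooth.*

*Proof.* We translate the chain locally by an element of $G$, and turn the resulting germs back into polynomials. This will give a retraction of $\mathcal P_w$ onto $\mathcal X^e_w$ near $y_0$, with values in $\mathcal Y_w$. We work with germs of complex analytic spaces, possibly nonreduced.

*Step 1: local deformation.* Let $\Sigma$ be the union of the $q^{\mathbb Z}$-orbits of the roots of $Q^0$. Choose a point $a$ in each of the finitely many $p^{\mathbb Z}$-orbits in $\Sigma$. Let $\Xi$ be the variety of finite chains in $\mathcal F$ whose steps have the same nodes as the steps $(m,i)$ with $|m|\le m_0$, where $m_0$ is large. It is closed in a power of $\mathcal F$. It is smooth, being a tower of $(\mathbb C^2\setminus0)$-bundles over $\mathcal F$.

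Over $\mathcal X^e_w$, the Plücker vectors of the chain of §2.2 are polynomial in $z$. They satisfy the equations of $\Xi$, because they do so as power series. They do not vanish at $(y_0,a)$. So they define a germ
$$\gamma_a:(\mathcal X^e_w\times\mathbb C,(y_0,a))\to\Xi .$$
Since $\Xi$ is smooth, we can extend $\gamma_a$ to a holomorphic germ on $\mathcal P_w\times\mathbb C$.

For $g\in G$ near $1$, evaluate $\Delta$, $\tilde\Delta$ and $\ell$ on $\gamma_a(y,z)\,g$, and remove the constants and shifts in (8). For fixed $i$, the points $p^mq^{\xi_i}a$ run through $\Sigma$ exactly once. So for each $i$, and each $c$ in any prescribed finite part of $\Sigma$, we get well-defined germs
$$Q_i^\sharp,\quad\tilde Q_i^\sharp,\quad\Lambda_i^\sharp\qquad\text{at }(z,y,g)=(c,y_0,1).$$
By (7) they satisfy (4). On $\mathcal X^e_w\times\{1\}$ they restrict to $Q_i,\tilde Q_i,\Lambda_i$.

*Step 2: return to polynomials.* Apply Weierstrass preparation to $Q_i^\sharp$ at each root of $Q_i^0$. This gives a polynomial $Q_i'$ of degree $v_i$ with constant term $1$, holomorphic in $(y,g)$, such that $U_i=Q_i'/Q_i^\sharp$ is a unit at every $c$.

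By Weierstrass division and the Chinese remainder theorem, there is a unique polynomial $f_i$ of degree $<2v_i$, holomorphic in $(y,g)$, such that
$$\Lambda_i':=\Lambda_i+zf_i\equiv\Lambda_i^\sharp\,\Theta_i[U]\pmod{Q_i'^+Q_i'^-}.$$
Here $\Lambda$ is the second component of $y$. Since $w_i\ge2v_i$, we obtain a holomorphic germ $\varrho(y,g)=(Q',\Lambda')$ with values in $\mathcal P_w$. On $\mathcal X_w^e\times\{1\}$ we have $U=1$ and $f_i=0$. So there $\varrho$ is the inclusion, as a morphism of analytic spaces.

*Step 3: the values lie in $\mathcal Y_w$.* Let $R_i$ be a polynomial congruent to $U_i\tilde Q_i^\sharp$ modulo $Q_i'$. Modulo $Q_i'^+Q_i'^-$ we have
$$\Lambda_i'\,\Pi_i[Q']\equiv U_i^+U_i^-\Lambda_i^\sharp\,\Pi_i[Q^\sharp]=\mathrm{Wr}_i(Q_i',U_i\tilde Q_i^\sharp)\equiv\mathrm{Wr}_i(Q_i',R_i).$$
By (10), all $\tilde Q_i'$ are polynomials.

Suppose $Q'$ is not coprime. By (8), some member of some $\gamma_a(y,z)g$ then lies, for some $z$ near $a$, in a set $\{\Delta_k=\Delta_l=0\}$ with $k\ne l$. This set is an intersection of two distinct Schubert divisors, so it has codimension two in the homogeneous space $\mathcal F$. For fixed $y$, the pairs $(z,g)$ for which this happens have dimension at most $\dim G-1$. Hence $\varrho(y,g)\in\mathcal N_w$ for almost all $g$. By continuity, $\varrho_1(y):=\varrho(y,1)$ lies in $\mathcal Y_w$.

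*Step 4: conclusion.* Since $\mathcal P_w$ is reduced, $\varrho_1$ factors through $\mathcal Y_w$ as a morphism. Its restriction to $\mathcal X^e_w$ is the inclusion. So $\mathcal X^e_w\subset\mathcal Y_w$ near $y_0$, and Proposition 10 gives equality.

Finally, $\varrho_1$ is idempotent with image $\mathcal Y_w$, and we use H. Cartan's linearization. In coordinates centred at $y_0$, let $T$ be the derivative of $\varrho_1$ at $y_0$. The local isomorphism $y\mapsto T\varrho_1(y)+(1-T)(y-\varrho_1(y))$ conjugates $\varrho_1$ to the linear projection $T$. So the image is smooth. ∎

## 6. Proofs of the main results

Given $\Lambda$ and $\mu=\lambda-v$, choose $w_i\ge\max(2v_i,\deg\Lambda_i)$.

### Theorem A(1)

By Proposition 5, an eigenvalue on $M(\Lambda)_\mu$ gives a point of $\mathcal S_w=\mathcal Y_w\subset\mathcal X^e_w$. Uniqueness is Lemma 1(b). ∎

### Theorem A(2)

*Existence.* Let $Q\in\mathrm{Op}(\Lambda)_\mu$. By Propositions 11 and 9, $(Q,\Lambda)\in\mathcal Y_w=\mathcal S_w$. So $\chi_{Q,\Lambda}$ is an eigenvalue on $M(\Lambda)_\mu$.

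Suppose it occurs on a composition factor $L(\Lambda')$. Then it occurs on $M(\Lambda')$. By part (1), some gauge transform $(QD,\Lambda\Theta[D])$ with $\Lambda\Theta[D]=\Lambda'$ has polynomial Plücker vectors. The Plücker vectors of $(Q,\Lambda)$ vanish nowhere, so $D$ is polynomial. The highest weight of $L(\Lambda')$ is then $\lambda+\sum(\deg D_i)\alpha_i$. It is also at most $\lambda$. So $D=1$ and $\Lambda'=\Lambda$.

Let $E\subset M(\Lambda)_\mu$ be the generalized eigenspace. By what we just proved, $E$ lies in the submodule generated by the highest vector, and it maps isomorphically onto the generalized eigenspace in $L(\Lambda)$.

*The dimension of $E$.* Let $\mathcal O_Q$ be the local ring of $\mathrm{Op}(\Lambda)_\mu$ at $Q$. By Proposition 11 it is the local ring of a fibre of the projection $\mathcal Y_w\to\mathbb C^N$ to the space of all $\Lambda$. This projection has finite fibres, and $\mathcal Y_w$ is smooth of dimension $N$ at our point. So $\mathcal O_Q$ is a finite-dimensional complete intersection, and its dimension is the number of nearby points in a generic nearby fibre. By Proposition 9 these points are simple eigenvalues of the chain with $N$ sites. By continuity of the spectrum and Lemma 6, their number is $\dim E$. Thus
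$$\dim E=\dim\mathcal O_Q .$$

*Cyclicity of $E$.* We symmetrize over the sites, as in [MTV]. Let $b$ be variables for the original sites, with actual value $b^0$, and let $b'$ be variables for the added sites. Let $\Gamma$ be the group of colour-preserving permutations of $b$ and of $b'$ separately. Put
$$\mathcal O=\mathbb C[b^{\pm1},b'],\qquad\mathcal O_0=\mathcal O^\Gamma .$$
Let $\mathbb M$ be the free $\mathcal O$-module $(M(b)\otimes M(b'))_{\lambda+\lambda'-v}$. Let $\mathcal B\subset\operatorname{End}\mathbb M$ be generated by $\mathcal O_0$ and the coefficients of $\mathsf Q$. It is reduced, because the generic spectrum is simple.

The variety $\operatorname{Spec}\mathcal O_0$ parametrizes pairs of polynomial tuples. Their product map to $\mathbb C^N$ is étale at $(\Lambda,1)$. Indeed, its derivative $(f,f')\mapsto f+\Lambda f'$, where $\deg f_i\le\deg\Lambda_i$ and $f_i(0)=f_i'(0)=0$, is injective by degree. So near the point $y=(Q,b^0,0)$, the scheme $\operatorname{Spec}\mathcal B$ is an étale pullback of $\mathcal Y_w$. Hence $\mathcal B_y$ is regular, and its fibre over $(\Lambda,1)$ is $\mathcal O_Q$.

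For generic parameters, $M(b)$ and $M(b')$ are simple. So each is isomorphic to any reordering of itself by a unique isomorphism fixing the highest vector. This gives a semilinear action of $\Gamma$ on $\mathbb M\otimes\operatorname{Frac}\mathcal O$ that commutes with $\mathsf Q$. Let $\mathcal M\subset\mathbb M$ be the set of invariant vectors.

The module $\mathcal M$ is a saturated $\mathcal O_0$-submodule of the finite free $\mathcal O_0$-module $\mathbb M$. So it is reflexive and satisfies Serre's condition $S_2$. It then satisfies $S_2$ over the finite extension $\mathcal B$ as well. By Galois descent and simplicity of the generic spectrum, it has rank one over $\mathcal B$. A reflexive module of rank one over a regular local ring is free. Therefore $\mathcal M_y\cong\mathcal B_y$.

Evaluate at $(b^0,0)$, apply $\pi$ from Lemma 6, and project to $E$. This gives a $\mathcal B$-linear map $\mathcal M_y\to E$. Let $\eta$ and $\eta'$ be the highest vectors of $M(b)$ and $M(b')$. For every $X\in U_q(\hat{\mathfrak g})$ of weight $-v$, the vector $(X\eta)\otimes\eta'$ lies in $\mathcal M$. Since $E\subset U_q(\hat{\mathfrak g})\eta$, the map is onto.

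So $E$ is a cyclic $\mathcal O_Q$-module of dimension $\dim\mathcal O_Q$. It is therefore the regular representation. The ring $\mathcal O_Q$ is generated by the coefficients of $\mathsf Q$, so it is the image of the Bethe algebra. A finite-dimensional local complete intersection has a one-dimensional socle, so the eigenvector is unique up to a scalar. ∎

### Theorem A(3)

By (3) and part (2), it suffices to show that $L(\Lambda')$ is a composition factor of $M(\Lambda)$ whenever $\Lambda'\le\Lambda$.

In simply laced type, every dominant monomial of $\chi_q(M(\Lambda))$ is the highest monomial of a composition factor [N, Theorems 14.3.2 and 14.3.10]. Indeed, these monomials label the nonempty strata of a conical quiver variety. The multiplicity is the dimension of the intersection cohomology stalk at the vertex, which is nonzero.

Let $\mathbf m$ and $\mathbf m'$ be the highest monomials of $\Lambda$ and $\Lambda'$. The relation $\Lambda'\le\Lambda$ says that $\mathbf m'=\mathbf m\prod A_{i,a}^{-e_{i,a}}$ with $e_{i,a}\ge0$. We must show that $\mathbf m'$ occurs in $\chi_q(M(\mathbf m))$.

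By multiplicativity we may assume that all variables are $Y_{i,s}:=Y_{i,a_0q^s}$ with $s\equiv\epsilon_i \pmod 2$, where $\epsilon$ is a two-colouring of $I$. Let $\mathbf m_{\le s}$ be the part of $\mathbf m$ with second index at most $s$. We claim that
$$\mathbf m_{\le s}\prod_{i,\ s'\le s+1}A_{i,s'}^{-e_{i,s'}}\quad\text{occurs in }\chi_q(M(\mathbf m_{\le s})).$$
This is trivial for $s\ll0$, and for $s\gg0$ it is what we need.

By induction and multiplicativity, $\mathbf n=\mathbf m_{\le s}\prod_{s'\le s}A_{i,s'}^{-e_{i,s'}}$ occurs. Take $i$ with $\epsilon_i\equiv s$. Since $\mathbf m'$ is dominant, the exponent of $Y_{i,s}$ in $\mathbf n$ is at least $e_{i,s+1}$.

The monomial $\mathbf n$ belongs to a simple $U_q(\widehat{\mathfrak{sl}}_2)$-subquotient at the node $i$ [FM, §3]. All monomials of $M(\mathbf m_{\le s})$ are $\mathbf m_{\le s}$ times products of the $A^{-1}$ [FM, Theorem 4.1]. So the highest monomial of this subquotient is $\mathbf n$ times factors $A_{i,s'}$ with $s'<s$. It contains no $Y_{i,s'}$ with $s'>s$.

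The subquotient is therefore a tensor product of string modules, at least $e_{i,s+1}$ of which end at $s$. Every lower monomial of such a string involves $A_{i,s+1}^{-1}$, so these strings contribute their highest monomials to $\mathbf n$. Lowering $e_{i,s+1}$ of them once shows that $\mathbf nA_{i,s+1}^{-e_{i,s+1}}$ occurs. The nodes with $\epsilon_i\equiv s$ are pairwise nonadjacent, so we can treat them one after another. This proves the claim. ∎

### Corollary B

Every simple module is a composition factor of some $M(\Lambda)$. So Theorem A(1), Theorem A(2) and (3) show that the map is well defined and onto. It is injective because pairs with the same $\chi$ are gauge equivalent.

If $\Lambda$ is minimal, (3) gives $\overline{\mathrm{Op}}(\Lambda)=\mathrm{Op}(\Lambda)$. The second part follows by summing Theorem A(2) over all eigenvalues. ∎

### Theorem C

Suppose $Q$ satisfies the conditions for admissibility other than the Bethe equations. Then $Q$ is coprime, and the $2v_i$ roots $xq_i^{\pm1}$ of $Q_i^+Q_i^-$ are distinct. For a polynomial $R$, the values of $(1-Z^{-\alpha_i})\mathrm{Wr}_i(Q_i,R)$ at $x/q_i$ and $xq_i$ are
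$$Q_i(x/q_i^2)R(x)\qquad\text{and}\qquad-Z^{-\alpha_i}Q_i(xq_i^2)R(x).$$
By (10), the Bethe equations hold exactly when all $\tilde Q_i$ are polynomials, and then $\tilde Q_i(x)\ne0$.

So an admissible solution lies in $\mathcal N_w\subset\mathcal X_w^e$. By (8), each Plücker vector has two coordinates without a common zero. This proves (1).

For (2), take $w_i=\deg\Lambda_i$. The admissible solutions form a nonempty open subset of the irreducible variety $\mathcal Y_w=\mathcal S_w$. Its complement has dimension less than $N$, so it misses the generic fibre. Simplicity of the spectrum is Proposition 9. ∎

**Remark.** The inclusion $\mathcal N_w\subset\mathcal X^e_w$ also addresses a question in [FKSZ, §7]. Let $G$ be simply laced and $Z$ nonresonant. Then every nondegenerate $Z$-twisted Miura–Plücker oper with $Q_i(0)\Lambda_i(0)\ne0$ for all $i$ is a $Z$-twisted Miura oper. No $w_0$-genericity assumption is needed.
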